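\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\rk}{rk}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathcal H}
\newcommand{\one}{\mathbf 1}

\title{Birch's theorem for highly singular hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count the integer zeros of an irreducible form $F$ of degree $d\ge3$ without assuming that its singular locus is small or that its $h$-invariant is large. We require only that one directional derivative of $F$ has a singular locus of codimension greater than $d^632^d$. The number of zeros of size at most $P$ outside a linear subspace is then $(c+o(1))P^{n-d}(\log P)^{b-1}$, where $c$ is a product of local densities and $1\le b\le d$. This proves Manin's conjecture for the hypersurface $F=0$, which may be singular in codimension two.
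\end{abstract}

\maketitle

\section{Introduction}

Let $F\in\Z[x_1,\dots,x_n]$ be a form of degree $d\ge3$ and let $\mathcal B$ be the unit ball of a norm on $\R^n$. The Hardy--Littlewood heuristic predicts that $F$ has about $\sigma_\infty\prod_p\sigma_p\cdot P^{n-d}$ integer zeros in $P\mathcal B$, where
\[\sigma_\infty=\lim_{\eta\to0}\frac{\operatorname{vol}\{x\in\mathcal B:|F(x)|\le\eta\}}{2\eta},\qquad
\sigma_p=\lim_{j\to\infty}\frac{\#\{x \bmod p^j:p^j\mid F(x)\}}{p^{j(n-1)}}.\]

For a form $A$, let $\rk(A)$ be the codimension of the complex variety $\nabla A=0$. Birch \cite{Bi} confirmed the prediction when $\rk(F)>(d-1)2^d$, and his bound has been lowered by Browning and Prendiville \cite{BP} and by Diao and Wurzinger \cite{DW}. A second line of work uses the $h$-invariant, the least number of reducible rational forms with sum $F$. For cubic forms, Davenport and Lewis \cite{DL} obtained an asymptotic formula in a suitable box when $h\ge17$, and Bernert \cite{Be} did so when $h\ge14$. Schmidt \cite{Schm} treated all degrees. In their proof that cubic forms in ten variables have non-trivial zeros, Bonolis, Browning, Glas and Wang \cite{BBGW} ask for the weakest conditions under which an asymptotic formula can be proved.

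When $h$ is small the prediction can be false, and much less is known. For cubic equations, Watson \cite{Wa} proved solubility by fibring into quadrics, and Kumaraswamy and Rome \cite{KR} used such fibrations to find $\gg P^{n-9}$ zeros of any non-degenerate cubic form in $n\ge39$ variables. Asymptotic formulae exist for special shapes such as $z^3=yQ(x)$, see \cite{LWZ,LWW}.

We show that the hypothesis on $F$ can be replaced by the same kind of hypothesis on a single polar $\partial_aF=\sum a_i\,\partial F/\partial x_i$.

\begin{theorem}\label{thm.count}
Let $F$ be irreducible over $\Q$ and suppose that
\begin{equation}\label{eq.hyp}
\rk(\partial_aF)>d^6\,32^d\quad\text{for some }a\in\mathbb C^n.
\end{equation}
Then there are a proper subspace $\Lambda\subset\Q^n$ and positive integers $b\le d$ and $\nu$ such that
\[\#\{x\in(\Z^n\setminus\Lambda)\cap P\mathcal B:F(x)=0\}=(c+o(1))P^{n-d}(\log P)^{b-1},\]
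where
\[c=\frac{\sigma_\infty}{\nu}\prod_p\Big(1-\frac1p\Big)^{b-1}\sigma_p.\]
The local densities exist and the product converges. If $F$ has non-singular zeros over $\R$ and over every $\Q_p$, then $c>0$.
\end{theorem}

The integers $b$ and $\nu$ are explicit. Let $k$ be the codimension of $\Lambda$ and $G=F|_\Lambda$. If $k=1$ and the irreducible factors of $G$ over $\Q$ have multiplicities $\mu_i$, then
\begin{equation}\label{eq.b}
b=\sum_i\mu_i,\qquad \nu=(b-1)!\prod_i\mu_i!.
\end{equation}
If $k=2$ and $G=0$, then $b=2$ and $\nu=1$. In all other cases $b=\nu=1$.

The exponents are those of Manin's conjecture, in the form given for singular varieties by Batyrev and Tschinkel \cite{BT}.

\begin{theorem}\label{thm.manin}
Under the assumptions of Theorem \ref{thm.count}, the hypersurface $X\subset\mathbb P^{n-1}$ defined by $F$ is normal with canonical singularities, and its Batyrev--Manin invariants with respect to $\mathcal O(1)$ are $n-d$ and $b$. The number of rational points of height at most $B$ on $X\setminus\mathbb P(\Lambda)$ is
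\[\Big(\frac{c}{2\zeta(n-d)}+o(1)\Big)B^{n-d}(\log B)^{b-1}.\]
In particular, the smooth locus of $X$ satisfies the Hasse principle, and Manin's conjecture holds for $X$ whenever that locus is everywhere locally soluble.
\end{theorem}

By Bertini's theorem, $\rk(\partial_aF)\ge\rk(F)$ for generic $a$. Thus, apart from the size of the constant, which we have not optimised, \eqref{eq.hyp} is weaker than Birch's condition. The difference is considerable. If $A(z)$ is a non-singular form of degree $d-1$ in more than $d^632^d$ variables, then $F=yA(z)+G(z)$ satisfies \eqref{eq.hyp} for \emph{every} form $G$ of degree $d$. For $G=z_1^d$ we have $h=2$, and $X$ is singular in codimension two. This example also shows that a subspace must be removed, since $y=z_1=0$ gives $\gg P^{n-2}$ zeros.

For $d=3$, condition \eqref{eq.hyp} says that the generic rank $t$ of the Hessian is large. A cubic form is linear along the kernel of its Hessian at a generic point, so it essentially involves at most $t+\binom{t+1}2$ variables. Hence \eqref{eq.hyp} is automatic for non-degenerate cubic forms in sufficiently many variables.

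The first derivative in \eqref{eq.hyp} cannot be replaced by a second one. The quartic
\[2(x_3^2+\dots+x_n^2)^2-x_1^4+17x_2^4\]
has a second derivative of rank $n-2$. By the example of Lind and Reichardt it has no non-trivial rational zero, although for $n\ge6$ it has non-singular zeros everywhere locally.

\subsection*{Notation}
We put $r=d-1$ and $e(\alpha)=e^{2\pi i\alpha}$. For a real vector, $|x|$ is the maximum norm and $\|x\|$ is the distance to the nearest integer vector. The symbol $\E$ denotes an average over a finite set, or the mean value of a periodic function on a lattice. The positive numbers $\varepsilon$ and $\delta$ are small, the former arbitrarily so. Implied constants may depend on $F$, on $\varepsilon$ and on the weight $w$ below.

\subsection*{Setup}
Let $w\ge0$ be smooth and compactly supported on $\R^n$, and put
\[N(P)=\sum_{x\in\Z^n\setminus\Lambda,\ F(x)=0}w(x/P),\qquad
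\sigma_\infty(w)=\lim_{\eta\to0}\frac1{2\eta}\int_{|F|\le\eta}w.\]
Our goal is to prove that
\begin{equation}\label{eq.goal}
N(P)=\Big(\frac{\sigma_\infty(w)}{\nu}\prod_p\Big(1-\frac1p\Big)^{b-1}\sigma_p+o(1)\Big)P^{n-d}(\log P)^{b-1}.
\end{equation}
We use the parameters
\[g=r2^d,\qquad K=21d,\qquad \kappa=d^22^dg,\qquad R=d^516^d.\]

Either Birch's method applies to $F$, or we can construct $\Lambda$ and, as in \cite{Wa,KR}, count on its cosets. The main new ingredient is Lemma \ref{lem.weyl}, a Weyl inequality on these cosets which bypasses the leading form and draws its strength from the terms of degree $d-1$. For $k\ge2$ this is essentially enough. For $k=1$ we must also understand the congruence $G(z)\equiv0\pmod y$ in a box whose sides are comparable to the modulus.

\section{The geometric condition}

We use four standard properties of $\rk$, all consequences of the dimension theory of cones. It is subadditive, it is lower semicontinuous, it is at most $2$ for a product of two non-constant forms, and it drops by at most $2j$ on restriction to a subspace of codimension $j$.

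Let $\Gamma$ be the symmetric $d$-linear form with $\Gamma(x,\dots,x)=d!F(x)$, and let $\mathcal Z$ be the Zariski closure of the set of \emph{rational} points $(h_1,\dots,h_r)$ with $\Gamma(h_1,\dots,h_r,\cdot)=0$. We call $F$ \emph{good} if $\mathcal Z$ has codimension greater than $g$.

\begin{lemma}\label{lem.good}
If $F$ is good, then \eqref{eq.goal} holds with $\Lambda=0$ and $b=\nu=1$, and the product converges absolutely.
\end{lemma}
\begin{proof}
The variety $\mathcal Z$ has $O(H^{rn-g-1})$ integer points of size at most $H$. In proving his asymptotic formula and the absolute convergence of the singular series and integral, Birch \cite[\S\S3--5]{Bi} uses the hypothesis $\rk(F)>g$ only to obtain this bound. See also \cite[Propositions I and II]{Schm}. The passage from boxes to smooth weights is by partial summation.
\end{proof}

Until Section \ref{sec.synthesis} we assume that $F$ is not good. The Taylor expansion in the next proof goes back to Schmidt \cite{Schm}; for related multilinear and rational versions see \cite{KLP,BL}.

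\begin{lemma}\label{lem.taylor}
There are a subspace $\Lambda_0\subset\Q^n$ of codimension $k_0\le g$ and integral forms $\phi_{i,I}$, indexed by $i\le g$ and $\emptyset\ne I\subsetneq\{1,\dots,r\}$ and multilinear in $(h_j)_{j\in I}$, such that
\begin{equation}\label{eq.taylor}
\Gamma(h_1,\dots,h_r,a)=\sum_{i,I}\phi_{i,I}\,\psi_{i,I,a}\qquad(a\in\Lambda_0),
\end{equation}
where $\psi_{i,I,a}$ is multilinear in $(h_j)_{j\notin I}$.
\end{lemma}
\begin{proof}
Rational points are dense in $\mathcal Z$, so there is a smooth rational point $o$ at which $\mathcal Z$ has codimension at most $g$. Near $o$ its ideal is generated by rational polynomials $f_1,\dots,f_g$ vanishing at $o$. Hence
\[\Gamma(o+h,a)=\sum_i f_i(o+h)\,u_i(h,a),\]
where the $u_i$ are rational power series in $h$, which we may take to be linear in $a$. Compare the parts of multidegree $(1,\dots,1)$ in $h$. On the left we obtain $\Gamma(h,a)$. On the right we obtain a sum as in \eqref{eq.taylor} together with terms for $I=\{1,\dots,r\}$, and these carry the factors $u_i(0,a)$. Define $\Lambda_0$ by the $g$ equations $u_i(0,a)=0$ and clear denominators.
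\end{proof}

\begin{lemma}\label{lem.Lambda}
There is a proper subspace $\Lambda\supset\Lambda_0$ of $\Q^n$ such that $\rk(\partial_aF|_{\Lambda_0})>R-2g$ for all $a\in\Q^n\setminus\Lambda$.
\end{lemma}
\begin{proof}
Let $\Lambda$ be spanned by $\Lambda_0$ and all rational $a$ with $\rk(\partial_aF)\le R$. We need only show that it is proper. Setting $h_1=\dots=h_r$ in \eqref{eq.taylor} gives $\rk(\partial_aF)\le2^dg$ for $a\in\Lambda_0$. By subadditivity, every $a\in\Lambda$ satisfies $\rk(\partial_aF)\le2^dg+gR<d^632^d$. By semicontinuity, \eqref{eq.hyp} holds for some rational $a$.
\end{proof}

After a unimodular substitution, $\Lambda$ and $\Lambda_0$ are defined by the vanishing of the first $k$ and the first $k_0$ coordinates. We write $x=(y,z)$ with $y\in\Z^k$ and $z\in\Z^m$, so that $G(z)=F(0,z)$. If $k=1$, then $G\ne0$ because $F$ is irreducible.

\section{The minor arcs}

For $\alpha\in\R$, $\xi\in\R^m$ and $\beta\in\R^k$, put
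\[S_y(\alpha,\xi)=\sum_{z\in\Z^m}w\Big(\frac yP,\frac zP\Big)e(\alpha F(y,z)+\xi\cdot z),\qquad
\HH(\beta)=\min_{q\in\mathbb N}\max(q,P^r\|q\beta\|).\]

\subsection{Preliminaries}
We need a small variant of the Weyl inequality of Dietmann \cite{Di} and Schindler \cite{Schi}, in which only some of the coefficients are approximated.

\begin{lemma}\label{lem.classical}
Let $\Gamma_1,\dots,\Gamma_{k_0}$ be integral forms of degree $r$ in $N$ variables. Assume that $\rk(\sum\lambda_i\Gamma_i)>2^r(r-1)g\kappa$ for all $\lambda\in\Q^{k_0}$ with $(\lambda_1,\dots,\lambda_k)\ne0$. Let $\varphi$ be the sum of $\sum\beta_i\Gamma_i$ and a real polynomial of degree less than $r$. If the sum of $e(\varphi)$ over a box in $[1,H]^N$ has modulus at least $H^{N-\kappa}$, then there is a positive integer $q\ll H^{1/2}$ with $\|q\beta_i\|\ll H^{1/2-r}$ for $i\le k$.
\end{lemma}
\begin{proof}
Let $\theta=1/(2g(r-1))$ and $B=H^{(r-1)\theta}$. Let $\Psi_{ij}$, for $j\le N$, be the integral $(r-1)$-linear forms attached to $\Gamma_i$. By \cite[Lemma 2.4]{Bi}, whose proof is uniform in the box and the lower order terms, there are
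\[\gg H^{(r-1)N\theta-2^{r-1}\kappa-\varepsilon}\]
tuples of $r-1$ integer vectors of size at most $H^\theta$ at which $\|\sum_i\beta_i\Psi_{ij}\|<BH^{-r}$ for all $j$. Let $V\subset\Q^{k_0}$ be spanned by the vectors $(\Psi_{ij})_i$ arising from all these tuples and all $j$.

If $\lambda\perp V$, then the number of tuples is $\ll H^{\theta((r-1)N-\rk(\sum\lambda_i\Gamma_i))}$, uniformly in $\lambda$, by \cite[Lemma 3]{Di}. For large $H$ this forces $\lambda_1=\dots=\lambda_k=0$. So $V$ contains the first $k$ unit vectors. Choose a basis of $V$ among the spanning vectors, whose entries are $O(B)$. By Cramer's rule there is a positive integer $q\ll B^g=H^{1/2}$ such that $q$ times each of these unit vectors is an integral combination of the basis, with coefficients $O(B^{g-1})$. The claim follows.
\end{proof}

\subsection{Differencing along a multilinear variety}
We apply van der Corput differencing, in the spirit of \cite{HB,BP}, with the shifts confined to the variety $\phi_{i,I}=0$. There, $d-1$ differences already annihilate the terms of degree $d$. The shifts are multiples $Lh$ of short vectors $h$, so that confining them costs a power of $|h|$ rather than of $P$.

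\begin{lemma}\label{lem.weyl}
Uniformly in $y$, $\alpha$ and $\xi$, we have $S_y(\alpha,\xi)\ll P^m\HH(\alpha y)^{-K}$.
\end{lemma}
\begin{proof}
Fix the first $k_0$ coordinates $t_1,\dots,t_{k_0}$ of $x$, and let $f$ be the summand as a function of the remaining $m_0=n-k_0$ coordinates. As $\HH\le P^r$, it suffices to prove the following: if $H\le P$ is a sufficiently large integer and $|\sum f|\ge P^{m_0}H^{-Kr}$, then $\HH(\alpha y)\le H^r$.

Let $L\le P/H$ be a positive integer. Suppose that $f_0$ is supported in a cube of side $O(P)$, and that $\sim$ is an equivalence relation on $\{1,\dots,H\}^{m_0}$ with at most $M$ classes. Write $\sum f_0=\E_h\sum_vf_0(v+Lh)$. Cauchy's inequality, applied to the sum over $v$ and over the classes, gives
\begin{equation}\label{eq.vdc}
\Big|\sum f_0\Big|^2\ll MP^{m_0}\,\E_{h,h'}\one_{h\sim h'}\sum_vf_0(v+L(h-h'))\overline{f_0(v)}.
\end{equation}

Put $u_j=h_j-h_j'$, regarded as a vector in $\Lambda_0$. Let $f_j$ be the $j$-fold multiplicative difference of $f$ with shifts $Lu_1,\dots,Lu_j$. Let $\chi_j$ indicate that $\phi_{i,I}(u)=0$ whenever $I\subset\{1,\dots,j\}$, and set
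\[A_j=\E_{h_1,h_1',\dots,h_j,h_j'}\ \chi_j\,P^{-m_0}\sum f_j.\]
For fixed $u_1,\dots,u_{j-1}$, the $\phi_{i,I}$ with $\max I=j$ are at most $g2^{j-1}$ linear forms in the $j$-th vector, with values $O(H^j)$. Classify $h_j$ by these values. Cauchy's inequality and \eqref{eq.vdc} yield $|A_{j-1}|^2\ll H^{gj2^{j-1}}A_j$. Consequently
\[A_r\gg H^{-\kappa_1},\qquad \kappa_1=2^rKr+2^{r-2}r(r+1)g<\kappa.\]

The $r$-fold difference of $F$ at $x$ equals $L^r\Gamma(u_1,\dots,u_r,x+\frac L2\sum u_j)$. When $\chi_r=1$, identity \eqref{eq.taylor} reduces this to
\[L^r\sum_{i\le k_0}t_i\Gamma_i(u),\qquad \Gamma_i(u)=\Gamma(u_1,\dots,u_r,\mathbf e_i),\]
where $\mathbf e_i$ is the $i$-th unit vector. Detect the conditions in $\chi_r$ by additive characters. This introduces only phases of degree less than $r$, since each $I$ is a proper subset. Now fix the characters, $v$ and the $h_j'$, and remove the smooth weight by partial summation, using $LH\le P$. We obtain a sum over $(h_1,\dots,h_r)$ as in Lemma \ref{lem.classical}, with $N=rm_0$ and $\beta_i=L^r\alpha t_i$.

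To check the rank condition, let $a=\sum\lambda_i\mathbf e_i\notin\Lambda$ be rational. Intersecting the singular locus of $\sum\lambda_i\Gamma_i$ with the diagonal gives
\[\rk\Big(\sum\lambda_i\Gamma_i\Big)\ge\rk(\partial_aF|_{\Lambda_0})>R-2g>2^r(r-1)g\kappa.\]
Write $\beta=\alpha y$. We have shown that for some $Q\asymp H^{1/2}$ and every $L\le P/H$ there is a positive integer $q_L\le Q$ with $\|q_LL^r\beta\|\le QH^{-r}$.

Let $\vartheta=\|q_1\beta\|$, and take the largest $L\le P/H$ with $L^r\vartheta\le1/(2Q)$; the value $L=1$ qualifies. Then
\[L^r\vartheta\le q_LL^r\vartheta=\|q_1q_LL^r\beta\|\le Q^2H^{-r}.\]
Since $r\ge2$ and $H$ is large, it follows that $(L+1)^r\vartheta\le1/(2Q)$. Maximality forces $L+1>P/H$. Hence $P^r\vartheta\le H^r$, and $\HH(\beta)\le H^r$ as required.
\end{proof}

\section{The singular series and the singular integral}

Define
\[\rho(D)=\E_z\one_{D\mid G(z)},\qquad I(t,\gamma,\xi)=\int_{\R^m}w(t,z)e(\gamma F(t,z)-\xi\cdot z)\,dz.\]

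\begin{lemma}\label{lem.local}
a) If $\alpha,\xi$ are rational and $\alpha y$ has least common denominator $q$, then $\E_ze(\alpha F(y,z)+\xi\cdot z)\ll q^{-K}$.

b) We have $I(t,\gamma,\xi)\ll(1+|\gamma t|)^{-K}$.

c) If $G\ne0$, then $I(t,\gamma,\xi)\ll|\gamma|^{-1/d}$, and $\rho(p^j)\ll\min(p^{-1},p^{-j/d})$ for $j\ge1$.
\end{lemma}
\begin{proof}
For a), let $P\to\infty$ in Lemma \ref{lem.weyl}, with a weight that is positive at the origin. For b), do the same with $S_y(\gamma P^{-d},-\xi/P)$ and $y=Pt+O(1)$. For c), restrict to lines in an integral direction $v$ with $G(v)\ne0$. On them $F$ and $G$ have degree $d$ and leading coefficient $G(v)$, so the first bound is van der Corput's lemma. For the second, such a polynomial has $O(1)$ roots modulo $p$, and it is divisible by $p^j$ only within $p$-adic distance $O(p^{-j/d})$ of a root.
\end{proof}

Let $y\ne0$ and let $D$ be the greatest common divisor of its coordinates, so that $F(y,z)\equiv G(z)\pmod D$. Put
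\[A_y(q)=\sum_{\substack{a\bmod q\\(a,q)=1}}\E_z\one_{D\mid G(z)}\,e\Big(\frac{aF(y,z)}{qD}\Big),\qquad \mathfrak S(y)=D\sum_{q\ge1}A_y(q).\]
Each mean value is at most $\rho(D)$ in modulus. It is also $O(q^{-K})$, as we see by detecting $D\mid F$ with characters and using Lemma \ref{lem.local}a). Hence
\begin{equation}\label{eq.A}
A_y(q)\ll q^{1-K/2}\rho(D)^{1/2}.
\end{equation}
Since $D\sum_{q\mid M}A_y(q)=DM\,\E_z\one_{DM\mid F}$, we have $\mathfrak S(y)=\prod_p\sigma_p(y)$, where
\[\sigma_p(y)=\lim_{J\to\infty}p^J\,\E_z\one_{p^J\mid F(y,z)}.\]
The same argument at a single prime shows that $\sigma_p(y)$ is continuous on $\Z_p^k\setminus\{0\}$ and that
\begin{equation}\label{eq.sigma}
\sigma_p(y)=p^j\big(\rho(p^j)+O(p^{-2}\rho(p^j)^{1/2})\big)\qquad\text{if }p^j\,\|\,y.
\end{equation}
Let $\tau_p(j)$ be the integral of $\sigma_p(y)$ over the set $p^j\,\|\,y$.

The singular integral of a fibre is $\mathfrak I(t)=\int_\R I(t,\gamma,0)\,d\gamma$. By Lemma \ref{lem.local} it is continuous for $t\ne0$, and
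\begin{equation}\label{eq.I}
\int_\R|I(t,\gamma,0)|\,d\gamma\ll\begin{cases}|t|^{-1}&\text{always},\\|t|^{-1+1/(2d)}&\text{if }G\ne0.\end{cases}
\end{equation}

\begin{lemma}\label{lem.fubini}
The local densities exist, with $\sigma_p=\sum_{j\ge0}\tau_p(j)$ and $\sigma_\infty(w)=\int\mathfrak I(t)\,dt$.
\end{lemma}
\begin{proof}
We always have $k\ge2$ or $G\ne0$, so \eqref{eq.I} is integrable in $t$. By Fourier inversion it dominates $(2\eta)^{-1}\int_{|F|\le\eta}w(t,z)\,dz$, which tends to $\mathfrak I(t)$. This proves the real case. If $p^j\,\|\,y$ with $j\le J$, then $p^J\E_z\one_{p^J\mid F}\ll p^j\rho(p^j)^{1/2}$, and this majorant is integrable over $\Z_p^k$. The remaining $y$ contribute at most $p^{J(1-k)}\rho(p^J)$, which tends to zero.
\end{proof}

Finally, the fibre over $y$ contributes to $N(P)$ the amount
\[N_y=\int_0^1T_y(\beta)\,d\beta,\qquad T_y(\beta)=\sum_{z:\,D\mid G(z)}w\Big(\frac yP,\frac zP\Big)e\Big(\frac{\beta F(y,z)}D\Big).\]
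Only $|y|\ll P$ occur. As $T_y(\beta)$ is the average of $S_y((\beta+j)/D,0)$ over $j\bmod D$, Lemma \ref{lem.weyl} and the trivial bound give
\begin{equation}\label{eq.T}
T_y(\beta)\ll P^m\min\big(\rho(D),\HH(\beta y/D)^{-K}\big).
\end{equation}

\section{The major arcs for $k\ge2$}

Write $y=Dy_0$. We claim that
\begin{equation}\label{eq.meas}
\operatorname{meas}\{\beta\in[0,1]:\HH(\beta y_0)\le H\}\ll H^3P^{-r}|y_0|^{-1}.
\end{equation}
Suppose that $q\le H$ and that $q\beta y_0$ lies within $HP^{-r}$ of an integer vector. If $2H|y_0|<P^r$, then the $2\times2$ minors formed from this vector and $y_0$ vanish. The vector is therefore an integral multiple of the primitive vector $y_0$, and $\|q\beta\|\le HP^{-r}/|y_0|$. Otherwise $H\gg|y_0|$, and the obvious bound $O(H^2P^{-r})$ suffices. This proves the claim.

Fix a large $L$ and a small $\eta>0$. Our major arcs consist of the $\beta=a/q+\theta$ with $q\le L$, $(a,q)=1$ and $|\theta|\le LP^{-r}/|y_0|$. For large $P$ they are disjoint and contain all $\beta$ with $\HH(\beta y_0)\le L$. From \eqref{eq.T} and \eqref{eq.meas} we obtain
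\begin{equation}\label{eq.Ny}
N_y\ll P^{m-r}\rho(D)^{1/2}|y_0|^{-1},
\end{equation}
and the minor arcs contribute $O(L^{-1})$ times the right side. Summed over $y_0$, this right side is $O(P^{n-d}D^{1-k}\rho(D)^{1/2})$, and we gain a further factor $\eta$ if $|y|<\eta P$.

Suppose now that $|y|\ge\eta P$, and either that $D$ is bounded or that $G=0$ and $D\le P^{1-\eta}$. The function $\one_{D\mid G}\,e(aF/(qD))$ then has bounded period in $z$; for $G=0$ the period is $q$. Moreover $\gamma=\theta P^d/D$ ranges over $|\gamma|\le LP/|y|\le L/\eta$. Sorting $z$ into residue classes and using Lemma \ref{lem.local}b), we find that
\[N_y=P^{m-d}D\Big(\sum_{q\le L}A_y(q)\,\mathfrak I(y/P)+O\Big(\frac{\rho(D)^{1/2}P}{L|y|}\Big)+o(1)\Big).\]
For each $D$, the sum over $q$ is bounded and has period $L!$ in $y_0$. Primitive vectors are equidistributed in large boxes and in primitive residue classes. Using \eqref{eq.A}, \eqref{eq.I} and Lemma \ref{lem.fubini}, we conclude that, uniformly for these $D$,
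\[P^{d-n}\sum_{\gcd(y)=D}N_y=\sigma_\infty(w)\tau(D)+O\big((L^{-1}+\eta)D^{1-k}\rho(D)^{1/2}\big)+o(D^{1-k}),\]
where $\tau(D)=\prod_p\tau_p(v_p(D))$.

If $k\ge3$ or $G\ne0$, then $\sum D^{1-k}\rho(D)^{1/2}$ converges. Thus large $D$ are negligible by \eqref{eq.Ny}, and $\sum\tau(D)=\prod\sigma_p$ converges absolutely. This gives \eqref{eq.goal} with $b=\nu=1$.

If $k=2$ and $G=0$, then $\tau_p(j)=p^{-j}(1+O(p^{-2}))$ by \eqref{eq.sigma}, whence
\[\sum_{D\le P^{1-\eta}}\tau(D)=\Big((1-\eta)\prod_p(1-p^{-1})\sigma_p+o(1)\Big)\log P.\]
The larger $D$ contribute $O(\eta P^{n-d}\log P)$ to $N(P)$ by \eqref{eq.Ny}. Letting $L\to\infty$ and $\eta\to0$ gives \eqref{eq.goal} with $b=2$ and $\nu=1$.

\section{Intermezzo: The congruence $G(z)\equiv0\pmod y$}

From now on $k=1$. Let $G_i$ be the irreducible factors of $G$ over $\Q$, with multiplicities $\mu_i$, and define $b,\nu$ by \eqref{eq.b}. Let $\mathbb K_i$ be the field of definition of an absolutely irreducible factor of $G_i$, and let $a_i(p)$ be its number of primes of degree one above $p$.

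The singular points of $\prod G_i=0$ have density $O(p^{-2})$ modulo $p$. For large $p$, above a non-singular point lying on $G_i=0$, the condition $p^j\mid G$ means $p^{\lceil j/\mu_i\rceil}\mid G_i$. Hence for $j\ge1$,
\begin{equation}\label{eq.modp}
p^j\mid G\iff p\,\Big|\prod_{\mu_i\ge j}G_i\qquad\text{outside a set of density }O(p^{-2}).
\end{equation}
By the Lang--Weil estimate,
\begin{equation}\label{eq.LW}
\rho(p^j)=p^{-1}\sum_{\mu_i\ge j}a_i(p)+O(p^{-3/2}).
\end{equation}

\begin{lemma}\label{lem.mean}
We have $\sum_{y\le Y}y\rho(y)\ll Y(\log 2Y)^{b-1}$ and
\[\sum_{1\le y\le Y}\mathfrak S(y)=\Big(\frac1\nu\prod_p\Big(1-\frac1p\Big)^{b-1}\sigma_p+o(1)\Big)Y(\log Y)^{b-1},\]
where the product converges.
\end{lemma}
\begin{proof}
By homogeneity, $\sigma_p(y)$ depends only on $v_p(y)$. From \eqref{eq.sigma}, \eqref{eq.LW} and Lemma \ref{lem.local}c) we obtain
\[\sum_{y\ge1}\frac{\mathfrak S(y)}{y^{1+s}}=\prod_p\sum_{j\ge0}\frac{\sigma_p(p^j)}{p^{j(1+s)}}=\Xi(s)\prod_i\prod_{j=1}^{\mu_i}\zeta_{\mathbb K_i}(1+js),\]
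where the Euler product $\Xi$ converges absolutely for $\Re s>-\delta$. At $s=0$, the factor at $p$ in the middle expression is $\sigma_p/(1-p^{-1})$, by Lemma \ref{lem.fubini}. By Mertens' theorem for the fields $\mathbb K_i$, the product in the lemma converges, and it is $\prod\mu_i!$ times the coefficient of $s^{-b}$. If it vanishes, then so do some $\sigma_p$ and all $\mathfrak S(y)$. Otherwise Delange's Tauberian theorem \cite{Del} applies, since $\mathfrak S(y)\ge0$ and there is no other singularity on $\Re s=0$. The same argument applies to $y\rho(y)$.
\end{proof}

For $c\in\Z^m$ put $\rho(y,c)=\E_z\one_{y\mid G(z)}e(c\cdot z/y)$. By homogeneity this is unchanged when $c$ is multiplied by a unit modulo $y$, so it is multiplicative in $y$. Let $\mathcal C$ consist of $0$ and those $c$ for which the linear form $c\cdot z$ divides $G$. It lies on finitely many lines.

\begin{lemma}\label{lem.special}
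If $c\in\mathcal C\setminus\{0\}$, then $b\ge2$ and $\sum_{y\le Y}y|\rho(y,c)|\ll_cY$.
\end{lemma}
\begin{proof}
The first claim is clear. Let $p$ be large. The zeros of $G$ modulo $p$ with $c\cdot z\ne0$ are equidistributed among the non-zero values of $c\cdot z$, so $\rho(p,c)=p^{-1}+O(p^{-2})$. For $j\ge2$, the character $e(c\cdot z/p^j)$ is orthogonal to all functions of $z\bmod p$, so \eqref{eq.modp} gives $\rho(p^j,c)\ll\min(p^{-2},p^{-j/d})$. Thus $y|\rho(y,c)|$ is a convolution $1*f$ with $\sum|f(y)|/y<\infty$.
\end{proof}

The other frequencies are too numerous to be treated one at a time, because $m$ is not bounded in terms of $d$. We bound them in mean square by means of plane sections.

\begin{lemma}\label{lem.generic}
For $C\ge1$, let $V(y)=\big(\sum_{c\notin\mathcal C,\,|c|\le C}|\rho(y,c)|^2\big)^{1/2}$. Then
\[\sum_{y>2C}V(y)y^{1/(4d)}\ll C^{2+\varepsilon}.\]
\end{lemma}
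\begin{proof}
Consider pairs $\Pi=(v_1,v_2)$ of integer vectors with $G(v_1)\ne0$ such that, for generic $z$, the distinct absolutely irreducible factors of $G$ cut out distinct integral curves, of the same degrees, on the plane $z+t_1v_1+t_2v_2$. By Bertini's theorem, generic pairs have this property. Write $c_\Pi=(c\cdot v_1,c\cdot v_2)$. Call $u\in\Z^2$ \emph{admissible} if it is non-zero and not proportional to $(\ell(v_1),\ell(v_2))$ for any complex linear factor $\ell$ of $G$.

For each $\Pi$, the inadmissibility of $c_\Pi$ is a closed condition on $c$, and for $c\notin\mathcal C$ it fails when $\Pi$ is generic. By noetherianity there is a finite set of pairs such that, for every $c\notin\mathcal C$, one of the $c_\Pi$ is admissible. Parseval's identity gives
\[\lambda(y,u)^2:=\sum_{\substack{c\bmod y\\c_\Pi\equiv u}}|\rho(y,c)|^2=\E_z\big|\E_t\one_{y\mid G(z+t_1v_1+t_2v_2)}e(u\cdot t/y)\big|^2.\]
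For $y>2C$, the vectors $|c|\le C$ are distinct modulo $y$. So $V(y)$ is at most the sum of $\lambda(y,u)$ over our pairs and the $O(C^2)$ admissible $u\ll C$.

The function $\lambda(y,u)$ is multiplicative in $y$, and $\lambda(p^j,u)\ll p^{-j/d}$ as in Lemma \ref{lem.local}c). Exclude the $O(1)$ bad primes and those modulo which $u$ ceases to be admissible. All of these divide a non-zero integer of size $O(C^{d+1})$. We claim that $\lambda(p^j,u)\ll p^{-3/2}$ for the other primes.

Outside a set of $z$ of density $O(p^{-1})$, the defining property of $\Pi$ persists modulo $p$. For such $z$, the function $u\cdot t$ is non-constant on every component of the plane curve. The inner average is then $O(p^{-3/2})$ for $j=1$, by Bombieri's bound for exponential sums along curves \cite[Theorem 6]{Bo}. It is $O(p^{-2})$ for $j\ge2$, because \eqref{eq.modp} holds on the plane. For the exceptional $z$ it is $O(p^{-1})$. This proves the claim.

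Hence the Euler factors of $\sum_y\lambda(y,u)y^{1/(4d)}$ are $O(1)$ at the excluded primes and $1+O(p^{-9/8})$ elsewhere. The sum is therefore $O(C^\varepsilon)$.
\end{proof}

\section{The major arcs for $k=1$}

Here $m-r=n-d$. It suffices to treat $y>0$, since we may replace $w(x)$ by $w(-x)$.

\subsection{Small values of $y$}
Weyl's inequality, applied in a direction in which $G$ does not vanish, shows that $S_y(\alpha,0)\ll P^{m-4\delta}$ outside a set of $\alpha\in[0,1]$ of measure $O(P^{1/2-d})$. Taking the geometric mean with Lemma \ref{lem.weyl}, we find that
\[N_y=\int_0^1S_y(\alpha,0)\,d\alpha\ll P^{m+1/2-d}+P^{m-2\delta}\int_0^1\HH(\alpha y)^{-K/2}\,d\alpha\ll P^{n-d-2\delta}.\]
So the range $y\le P^\delta$ is negligible.

\subsection{Poisson summation}
Let $Y<y\le2Y$ with $P^\delta\le Y\ll P$, and put $Q=Y^{1/(20d)}$. The major arcs $\HH(\beta)\le Q$ have measure $O(Q^2P^{-r})$. By \eqref{eq.T}, the minor arcs contribute to $\sum_yN_y$ at most
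\[\ll YP^{n-d}Q^{2-K}\ll P^{n-d}Y^{-1/(20d)}.\]
On the major arcs, $\beta=a/q+\gamma P^{-r}$ with $(a,q)=1$ and $\max(q,q|\gamma|)\le Q$. Put $t=y/P$ and $Z=1+|\gamma|$. Poisson summation modulo $qy$ gives
\[T_y(\beta)=P^m\sum_{c\in\Z^m}\Sigma(c)J(c),\]
where
\[\Sigma(c)=\E_z\one_{y\mid G}\,e\Big(\frac{aF+c\cdot z}{qy}\Big),\qquad J(c)=I\Big(t,\frac\gamma t,\frac c{qt}\Big).\]
Lemma \ref{lem.local} and integration by parts show that, for every $N$,
\begin{equation}\label{eq.J}
J(c)\ll_N\min\big(Z^{-K},\ |\gamma/t|^{-1/d},\ (1+|c|/(qZ))^{-N}\big).
\end{equation}
In particular, the terms with $|c|>C=QP^\varepsilon$ are negligible.

Write $y=y_1y_2$ with $y_1\mid q^\infty$ and $(y_2,q)=1$. By the Chinese remainder theorem, $\Sigma(c)=\Sigma_1(c)\rho(y_2,c)$, where
\[\Sigma_1(c)=\E_z\one_{y_1\mid F}\,e\Big(\frac{\overline{y_2}(aF+c\cdot z)}{qy_1}\Big).\]
The argument for \eqref{eq.A} and Parseval's identity give
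\begin{equation}\label{eq.S1}
\Sigma_1(c)\ll q^{-K/2}\rho(y_1)^{1/2},\qquad\sum_{c\bmod qy_1}|\Sigma_1(c)|^2=\rho(y_1).
\end{equation}
We also note that $\sum_{y_1\mid q^\infty}\rho(y_1)^{1/2}y_1^{1/(4d)}\ll q^\varepsilon$ by Lemma \ref{lem.local}c).

\subsection{Frequencies outside $\mathcal C$}
As $c$ runs through a class modulo $qy_1$, the points $c/(qt)$ form a grid of mesh $P/y_2\gg1$. By Bessel's inequality, the sum of $|J(c)|^2$ over such a class is $O(1)$. Hence $\sum_c|\Sigma_1(c)J(c)|^2\ll\rho(y_1)$, and Cauchy's inequality yields
\[\sum_{c\notin\mathcal C,\ |c|\le C}\Sigma(c)J(c)\ll\rho(y_1)^{1/2}V(y_2).\]
If $y_2\le2C$, we instead subtract the $O(C)$ terms with $c\in\mathcal C$ from $P^{-m}T_y(\beta)$, and obtain the bound $O(C\rho(y))$ from \eqref{eq.T}. Inserting the factor $(y/Y)^{1/(4d)}\ge1$ and using Lemma \ref{lem.generic}, we see that the sum of these bounds over $y$ is $O(Q^2Y^{-1/(4d)}P^\varepsilon)$. After integration over the major arcs, these frequencies contribute
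\[\ll P^{n-d+\varepsilon}Q^4Y^{-1/(4d)}=P^{n-d+\varepsilon}Y^{-1/(20d)}.\]
This is negligible, also after summation over dyadic $Y\ge P^\delta$.

\subsection{Frequencies in $\mathcal C$}
The geometric mean of the three bounds in \eqref{eq.J}, with $N=6$, gives
\[\int_\R Z|J(c)|\,d\gamma\ll q^2(1+|c|)^{-2}t^{1/(3d)}.\]
Sum over all $0<y\ll P$ and all reduced fractions $a/q$ modulo $1$. By \eqref{eq.S1},
\begin{multline}\label{eq.dom}
\sum_y\sum_{q,a}\sum_{c\in\mathcal C}\int_\R qZ\,|\Sigma(c)J(c)|\,d\gamma\\
\ll\sum_q\sum_{y_1\mid q^\infty}\sum_{c\in\mathcal C}\frac{q^{4-K/2}\rho(y_1)^{1/2}}{(1+|c|)^2}\sum_{y_2\ll P/y_1}|\rho(y_2,c)|\Big(\frac{y_1y_2}P\Big)^{1/(3d)}.
\end{multline}
The outer triple sum converges. The innermost sum is uniformly $O((\log P)^{b-1})$ by Lemma \ref{lem.mean}, and for each fixed $c\ne0$ it is $o((\log P)^{b-1})$ by Lemma \ref{lem.special}. By dominated convergence, the non-zero frequencies contribute $o(P^{n-d}(\log P)^{b-1})$.

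For $c=0$ we extend the ranges to all $y$, $q$ and $\gamma$. The added terms have $y\le P^\delta$ or $qZ>P^{\delta/(20d)}$, so they are negligible thanks to the factors $t^{1/(3d)}$ and $qZ$ in \eqref{eq.dom}. Since $\sum_{q,a}\Sigma(0)=\mathfrak S(y)/y$ and $\int J(0)\,d\gamma=t\,\mathfrak I(t)$, we arrive at
\[N(P)=P^{m-d}\sum_{y\ne0}\mathfrak S(y)\mathfrak I(y/P)+o\big(P^{n-d}(\log P)^{b-1}\big).\]
Here $\mathfrak S$ is even, and $\mathfrak I$ is continuous away from $0$ and satisfies \eqref{eq.I}. Lemmas \ref{lem.mean} and \ref{lem.fubini} now give \eqref{eq.goal}.

\section{Synthesis}\label{sec.synthesis}

\subsection{The asymptotic formula}
We have proved \eqref{eq.goal} in all cases. Dilating $w$ by $\lambda$ multiplies $\sigma_\infty(w)$ by $\lambda^{n-d}$. Squeezing the indicator function of $\mathcal B$ between a smooth weight and a slight dilate of it therefore shows that $\sigma_\infty$ exists, and yields the formula in Theorem \ref{thm.count}. In each case the Euler product vanishes only if one of its factors does. A non-singular local zero makes the corresponding density positive, by Hensel's lemma or the implicit function theorem. This proves Theorem \ref{thm.count}, and M\"obius inversion gives the formula in Theorem \ref{thm.manin}.

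\subsection{The geometric invariants}
We read off the geometry of $X$ from the local densities. Let $\pi:\widetilde X\to X$ be a resolution over $\Q$, an isomorphism above the smooth locus, such that the preimage of the singular locus is a strict normal crossings divisor with geometric components $E_i$. The Leray form $dx/dF$ gives
\[K_{\widetilde X}+(n-d)\pi^*\mathcal O(1)=\sum a_iE_i,\qquad a_i\in\Z.\]
Let $\omega_p$ be the Leray measure of the primitive non-singular zeros in $\Z_p^n$. By Fatou's lemma, $\omega_p\le\sigma_p<\infty$. For large $p$, changing variables as in \cite{Den} expresses $\omega_p$ as $(1-p^{-1})p^{2-n}$ times a sum over $\widetilde X(\mathbb F_p)$. The term of a point is the mean of $\prod|f_i|_p^{a_i}$ over its residue disc, where the $f_i$ are local equations of the $E_i$. If some $a_i$ were negative, this would be infinite for large primes that split completely in a field of definition of the $E_i$. So all $a_i\ge0$. A non-normal hypersurface has a negative $a_i$ along its conductor. Hence $X$ is normal with canonical singularities.

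The divisor $\sum a_iE_i$ is thus effective and exceptional. The Batyrev--Manin invariants are therefore $n-d$ and $b(X)$, the dimension of the Galois invariants of
\[W=(\operatorname{Pic}\widetilde X_{\overline\Q}\otimes\Q)/\langle E_i:a_i>0\rangle;\]
see \cite{BT}. Canonical singularities are rational, so $H^1(\widetilde X,\mathcal O)=H^2(\widetilde X,\mathcal O)=0$. In the sum for $\omega_p$, a point contributes $O(p^{-1})$ if it lies on some $E_i$ with $a_i>0$, and $1$ otherwise. The Weil conjectures now give
\[\omega_p=(1-p^{-1})\big(1+p^{-1}\operatorname{tr}(\mathrm{Frob}_p\mid W)+O(p^{-3/2})\big).\]
As $n>d$, the affine cone over $X$ also has rational singularities. For such a hypersurface, $\sigma_p$ equals the Leray measure of the non-singular zeros in $\Z_p^n$, by Aizenbud and Avni \cite[\S3]{AA}. Thus $\sigma_p=\omega_p/(1-p^{d-n})$. By the Chebotarev density theorem, the product of $(1-p^{-1})^{b(X)-1}\sigma_p$ over large $p$ converges to a non-zero limit. We have shown the same with $b$ in place of $b(X)$. Hence $b=b(X)$, which completes the proof of Theorem \ref{thm.manin}.

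\end{document}
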